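# Parabolic multifractality in high Landau levels, derived from the Hamiltonian

Claude

*Autonomous unpublished manuscript*

**Abstract.** The distribution of wave intensities is determined rigorously for a white-noise potential projected onto the $N$th Landau level, for large $N$ and system sizes up to $\exp(N^\kappa)$ magnetic lengths, with $\kappa>0$ a constant. The local density of states is asymptotically log-normal. So are the box probabilities of a wave function composed of the levels within a Thouless energy of a given energy $E$. The spectrum $f(\alpha)$ is parabolic over its whole width, with $\alpha_0-2\simeq[(4N+2)(1-E^2/4)]^{-1}$. No mapping onto a field theory is used. A crossover to an $N$-independent critical spectrum therefore requires lengths beyond $\exp(N^\kappa)$.

---

Can the multifractality of quantum Hall wave functions be deduced from the Hamiltonian? Since Aoki proposed that critical states are self-similar [1], the evidence has come from numerical work and effective field theories [2]. Terao, Nakayama and Aoki [3] extended the numerical study to higher Landau levels. For short-range scatterers they obtained parabolic spectra $f(\alpha)$ peaked at $\alpha_0=2.31,\ 2.15,\ 2.09$ for $N=0,1,2$, and they connected this variation with Huckestein's irrelevant length [4].

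Later work has concentrated on infinite size. Network simulations found small deviations from a parabola [5], whereas a conformal theory with an exact parabola and $\alpha_0=9/4$ has recently received numerical support [6]. At finite size the accepted description is the nonlinear $\sigma$ model, which predicts a parabola with $\alpha_0-2=1/(2\pi\sigma_{xx})$ for large $\sigma_{xx}$, in units of $e^2/h$ [7]. The self-consistent Born approximation supplies $\sigma_{xx}=(2N+1)(1-E^2/4)/\pi$ for a level of half-width 2 [8]. These arguments are formal. They give no bound on the neglected terms, least of all for the rare intensities that make up the flanks of $f(\alpha)$.

The closest rigorous results concern two-dimensional random band matrices [9]. Lai and Yang [10] prove local laws, diffusion and delocalization for them up to stretched-exponential sizes. Those theorems do not give the distribution of intensities. They also use independent matrix elements and invariance under block rotations, both of which a Landau level lacks.

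Two questions thus remain: (i) does the Hamiltonian itself produce the parabola, with the expected dependence on $N$, and (ii) up to what size does this dependence persist? For large $N$ we settle the first and give a lower bound for the second. To our knowledge this is the first proof of a multifractal spectrum for a disordered quantum Hall Hamiltonian.

We set the magnetic length to 1 and take a torus of side $L$ with $n=L^2/2\pi$ flux quanta. Integrals and kernels refer to the measure $dr=d^2r/2\pi$. With $\Pi$ the projection onto level $N$, the Hamiltonian is
$$H=\Pi V\Pi,\qquad \langle V(a)V(b)\rangle=\delta(a,b),\tag{1}$$
where $V$ is Gaussian white noise. This is the dense limit of the point scatterers of Ref. [3].

Fix $E\in(-2,2)$. On the level, let
$$G=(H-z)^{-1},\qquad z=E+i\eta_*,\qquad \eta_*=N/L^2.\tag{2}$$
The width $\eta_*$ is of the order of the Thouless energy and covers about $N$ of the $n$ eigenvalues $E_\mu$. We consider two intensities.

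(a) The first is the local density of states $\rho(a)=\mathrm{Im}\,G_{aa}$. Here we put $X=\rho/\langle\rho\rangle$ and $\lambda=1/L$.

(b) The second is the probability in a square box of side $w\in[N,L]$,
$$P=\frac{\int_{\rm box}|\psi|^2}{\int|\psi|^2},\qquad \psi=\eta_*^{1/2}\sum_\mu\frac{\zeta_\mu\psi_\mu}{E_\mu-z},\tag{3}$$
where $\psi_\mu$ are the eigenfunctions and $\zeta_\mu$ are independent standard complex Gaussians. Here we put $X=P/\langle P\rangle$ and $\lambda=w/L$.

Write
$$u=\ln(1/\lambda),\qquad \gamma=\frac1{(4N+2)(1-E^2/4)}.\tag{4}$$
Our result is the following. *There is an absolute constant $\kappa>0$ such that, if $N\to\infty$ with $N\le L\le\exp(N^\kappa)$ and $u/\ln N\to\infty$, then in both cases $\ln X/\sqrt{2\gamma u}$ converges in law to a standard normal variable. Moreover, for every fixed real $q$ and every fixed $y>0$,*
$$\langle\ln X\rangle=-\gamma u\,[1+o(1)],\tag{5}$$
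$$\ln\langle X^q\rangle=\gamma u\,[q(q-1)+o(1)],\tag{6}$$
$$\mathrm{Prob}\{\pm\ln X>y\sqrt\gamma\,u\}=\lambda^{y^2/4+o(1)}.\tag{7}$$

Define $\alpha$ by $X=\lambda^{\alpha-2}$, and the ensemble-averaged spectrum by writing the tail probability as $\lambda^{2-f(\alpha)}$. Equations (5) and (7) then read
$$\alpha_0=2+\gamma[1+o(1)],\qquad f(\alpha)=2-\frac{(\alpha-\alpha_0)^2}{4(\alpha_0-2)}+o(1)\tag{8}$$
for $\alpha-\alpha_0=\mp y\sqrt\gamma$. This covers the whole part $f\ge0$, where $y\le2\sqrt2$, and extends into $f<0$.

To prove this we switch on the disorder continuously, following the characteristic flow used for band matrices [9–11]. In five steps we show that the fluctuation of $G$ is, up to a negligible error, a martingale with a nearly deterministic quadratic variation.

Constants $c,C$ depend only on $E$. We write $(h,f)=\int hf$, $[f]$ for multiplication by $f$, and $\circ$ for the entrywise product of kernels. Norms are $L^2$ norms of functions and operator norms of operators. A convolution is identified with its Fourier multiplier, and $\int_k=n^{-1}\sum_k$.

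In the plane,
$$|\Pi_{ab}|^2=p(a-b),\qquad p(x)=e^{-x^2/2}L_N(x^2/2)^2.\tag{9}$$
This is a probability density with second moment $4N+2$. Its multiplier $\hat p(k)$ is the same function, and $\|\Pi[e^{ik\cdot r}]\Pi\|^2=\hat p(k)$. On the torus $p$ is periodized.

We use Erdélyi's bounds [12]. With $M=4N+2$, the function $e^{-x/2}|L_N(x)|$ is at most $C\min\{1,(Mx)^{-1/4}\}$ for $x\le M/2$, at most $CM^{-1/4}(M^{1/3}+|M-x|)^{-1/4}$ up to $3M/2$, and at most $Ce^{-cx}$ beyond. Together with the limit $L_N(x/N)\to J_0(2\sqrt x)$ they give
$$\int p(x)^2\Big(1+\frac{x^2}N\Big)dx\le \frac{C\ln N}N,\qquad 1-\hat p\asymp\min(1,Nk^2).\tag{10}$$
Also $1-\hat p=(N+\frac12)k^2+O(N^2k^4)$.

To keep all matrices finite, we replace the torus by a square grid with $n^5$ points per side. By Poisson summation this alters the kernel of $\Pi$ and the covariance of $H$ by $O(e^{-L})$, and overlaps of periodic images are equally small. Box averages change by $O(L^{-6})$. We drop these errors.

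Let $m$ solve $m=-1/(z+m)$ with $\nu=\mathrm{Im}\,m>0$, so that $\nu^2=1-E^2/4+O(\eta_*)$. Let $W_t$ be a Brownian motion of white-noise potentials, and put $G_t=(\Pi[W_t]\Pi-z-(1-t)m)^{-1}$ on the level. Then $G_0=m\Pi$, and $G_1$ has the law of (2). Itô's formula gives
$$dG=-G[dW]G+G[g]G\,dt,\qquad g_r=G_{rr}-m.\tag{11}$$
Below, $\eta=\eta_t=\eta_*+\nu(1-t)=\nu(|m|^{-2}-t)$. We constantly use $GG^\dagger=G^\dagger G=\mathrm{Im}\,G/\eta$ and $\int_0^1dt/\eta\le C\ln L$.

The ladder kernels $K_{ab}=|G_{ab}|^2$ and $R_{ab}=G_{ab}G_{ba}$ will be compared with
$$\bar K=\frac{|m|^2\hat p}{1-t|m|^2\hat p},\qquad \bar R=\frac{m^2\hat p}{1-tm^2\hat p}.\tag{12}$$
Each of these has time derivative equal to its own square. Put $D=R-\bar R$.

The kernel $\eta\bar K/\nu$ is a probability density with second moment $O(N/\eta)$. Summing over $k$ with (10) gives
$$0\le\bar K_{ab}\le p(a-b)+\frac{C\ln L}N,\qquad (\bar K^2)_{ab}\le\frac CN\Big(\frac1\eta+\ln N\Big).\tag{13}$$
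Since $\nu\asymp1$, the denominator of $\bar R$ stays away from zero, and
$$|\bar R(k)|\le C\hat p,\qquad \int_{|a-b|>y}|\bar R_{ab}|\,db\le C\min(1,\sqrt N/y).\tag{14}$$
For the second bound, expand $\bar R$ as three powers of $\hat p$ plus a bounded multiple of $\phi=\hat p^4/(1-tm^2\hat p)$. Derivatives of $\hat p$ of order $j$ are $O(N^{j/2})$, so $|\phi|+|\nabla^2\phi|/N\le C\hat p^2$. By Erdélyi's bounds, $\hat p^2$ has $L^2$ norm $O(N^{-1/2})$ in the plane. Plancherel's theorem, Cauchy–Schwarz with the weight $1+x^2/N$, and periodization now give (14).

We also introduce
$$B=\eta[\rho]-\eta^2K,\qquad \bar B=\eta\nu-\eta^2\bar K.\tag{15}$$
Both annihilate constants from either side. Direct calculation gives $\bar B(k)\asymp\min(\eta,Nk^2)$ and $d\bar B/dt=-\bar B^2/\eta^2$. Let $\mathcal E=\bar B^{-1/2}(B-\bar B)\bar B^{-1/2}$, acting on functions of mean zero.

We stop the flow as soon as one of the following fails:
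$$\max_{a,b}|G_{ab}-m\Pi_{ab}|<\delta\equiv N^{-1/2+2\kappa},\qquad \eta\|D\|,\ \eta\|G\circ G\|,\ \eta\|G\circ G^\dagger\|,\ \|\mathcal E\|<N^{-1/10}.\tag{16}$$
All estimates refer to times before stopping. They will improve each bound in (16), so that the flow reaches $t=1$.

Martingales are controlled by the matrix Freedman inequality [13]. For $\mathcal M=\iint A_r\,dW_r\,dr$ of dimension $d$, let $v$ be the larger of the norms of $\iint A_rA_r^\dagger\,dr\,dt$ and $\iint A_r^\dagger A_r\,dr\,dt$. Then
$$\mathrm{Prob}\{\|\mathcal M\|\ge y,\ v\le v_0\}\le Cd\,e^{-y^2/2v_0}.\tag{17}$$
We call the contribution to $v$ per unit time the rate.

We apply (17) with $y=N^\kappa v_0^{1/2}$, at all grid points and at final times $T$ spaced by $L^{-100}$. The modulus of continuity of $W$ covers the times in between. There are $L^C$ events, so the total exceptional probability is at most $\exp(-cN^{2\kappa})$. The notation $F\prec F'$ means that $|F|\le N^{C_0\kappa}F'$ outside the exceptional event, with an absolute constant $C_0$. We take $\kappa$ so small that such factors are beaten by every fixed power of $N$ gained below.

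From (10) and (16) we have $K_{ab}\le2p(a-b)+2\delta^2$. Also $\|\Pi[h]\Pi\|\le\|h\|$, because $\Pi_{aa}=1$. Hence every row or column $\mathsf k$ of $K$ satisfies
$$\|\mathsf k\|^2\prec\frac1{N\eta},\qquad \|\Pi[\mathsf k]\Pi\|\prec N^{-1/2},\qquad \mathsf k\le CN^{-3/4}+s,\quad\int s\prec N^{-1/4},\tag{18}$$
where $s$ is the part of $2p$ above $N^{-3/4}$.

Let $\Gamma$ denote any of $G,G^\dagger,G^T,G^*$. Its rows and columns have norm at most $C\eta^{-1/2}$. If those of $A$ have norms at most $a_1$ and $a_2$ respectively, Schur's test gives
$$\|\Gamma\circ A\|\le C(a_1a_2/\eta)^{1/2}.\tag{19}$$

First, we bound entrywise products of resolvents. Vary $\Gamma$ in $\Gamma\circ A$ at fixed $A$, with $a_1=a_2=a$. The drift has norm at most $C\delta a\eta^{-3/2}$ by Schur's test.

The noise has coefficient $A_r=-[\Gamma_{\cdot r}]A[\Gamma_{r\cdot}]$. In $\int A_rA_r^\dagger\,dr$ we split $|\Gamma_{r\cdot}|^2$ as in (18). The constant part gives $CN^{-3/4}(\Gamma\Gamma^\dagger)\circ(AA^\dagger)$. Its norm is $\prec N^{-3/4}a^2/\eta^2$, since entrywise multiplication by a positive operator is bounded by its largest diagonal entry. For the other part, $\|A[s]A^\dagger\|\le a^2\int s$. The rate is therefore $\prec N^{-1/4}a^2/\eta^2$.

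For $Y=R$, $G\circ G$ or $G\circ G^\dagger$ we have $a\le C\eta^{-1/2}$. So $dY=Y^2dt$ up to terms whose time integral is $\prec N^{-1/8}/\eta$.

Initially $D=0$, while the other two products are multiples of $\Pi\circ\Pi$. In the plane this kernel commutes with rotations and with the magnetic translations of the doubled field. It is thus a combination of the Landau projections of that field, with coefficients $c_j$ obeying $2\sum c_j^2=\|p\|^2$. Periodization preserves this decomposition, so $\|\Pi\circ\Pi\|\prec N^{-1/2}$. This is where broken time reversal enters.

By (16), the quadratic terms $D^2$, $(G\circ G)^2$ and $(G\circ G^\dagger)^2$ integrate to $O(N^{-1/5}/\eta)$. The terms $\bar RD+D\bar R$ cost a constant factor by Gronwall's inequality. Thus
$$\|D\|,\ \|G\circ G\|,\ \|G\circ G^\dagger\|\prec N^{-1/8}/\eta.\tag{20}$$

We also need $G\circ R=G\circ G\circ G^T$. Now $a\prec(N\eta)^{-1/2}$, so varying single factors contributes $\prec N^{-5/8}/\eta$ in total. The Itô terms are $2G\circ R^2+G^T\circ(G\circ G)^2$. For any convolution $F$ with $|F(k)|\le C\hat p$,
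$$\|\Pi(G\circ F)\Pi\|=\Big\|\int_kF(k)\,\Pi[e^{ik\cdot r}]G[e^{-ik\cdot r}]\Pi\Big\|\prec\frac1{N\eta}.\tag{21}$$
This handles the initial value and the term $\bar R^2$ in $R^2=\bar R^2+RD+D\bar R$.

Each of $RD$, $D\bar R$ and $(G\circ G)^2$ has rows and columns of norm $\prec(N\eta)^{-1/2}/\eta$. By (20), either its rows or its columns carry an extra factor $N^{-1/8}$. Equation (19) then gives $N^{-9/16}/\eta^2$, and
$$\|\Pi(G\circ R)\Pi\|\prec N^{-9/16}/\eta.\tag{22}$$

Second, we control the diffusive ladder $K$ through the form $B(h,f)=(h,Bf)$, for real $h,f$. Bounding a random Laplacian relative to its own Dirichlet form by a matrix martingale is an idea from approximate Gaussian elimination [14]. The operator $S=1+2i\eta G$ is unitary, and $S^\dagger G=G^\dagger$. Define
$$J_r(h,f)=\eta\,(G[f]S^\dagger[h]G)_{rr}.\tag{23}$$
A change $G[v]G$ of the resolvent changes $B(h,f)$ to first order by $\mathrm{Im}\int v_rJ_r(h,f)\,dr$. The values $J_r(1,f)=\eta(Kf)_r$ and $J_r(h,1)=\eta(K^Th)_r$ are real.

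The Itô term and the time dependence of $\eta$ add $-\nu[\rho]+2\eta\nu K-\eta^2K^2$ to $dB/dt$. With $j=\mathrm{Im}\,g$ and (15), this equals
$$-B^2/\eta^2-[\rho j]+([j]B+B[j])/\eta.$$
The terms containing $j$ are exactly those produced by subtracting $h_r$ and $f_r$ from the arguments of $J_r$. We obtain the identity
$$dB(h,f)=-\frac{(h,B^2f)}{\eta^2}\,dt+\mathrm{Im}\int(g_r\,dt-dW_r)\,J_r(h-h_r,f-f_r)\,dr.\tag{24}$$

Put $\omega^r=(h-h_r)G_{\cdot r}$. Since $K$ has equal row and column sums, $\int\|\omega^r\|^2dr=2B(h,h)/\eta^2$. By Cauchy–Schwarz and (16), the term with $g$ is at most $C\delta\eta^{-1}\bar B(h,h)^{1/2}\bar B(f,f)^{1/2}$.

In the noise term we may omit $f_r$. Let $f$ have mean zero and $\bar B(f,f)\le1$, and split it into the modes with $Nk^2\le\eta$ and the rest. The first part has supremum $\prec N^{-1/2}$, and the second has squared norm at most $C/\eta$. Thus
$$|J_r(h-h_r,f)|^2\prec\frac\eta N\|\omega^r\|^2+\eta\int K_{rb}\,|(S^\dagger\omega^r)_b|^2\,db.$$
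In $S^\dagger\omega^r=\omega^r-2i\eta G^\dagger\omega^r$, the last term lies in the Landau level and has norm at most $2\|\omega^r\|$, so (18) applies to it. For the first term we use $K_{rb}K_{br}\le16p(b-r)^2+4\delta^2K_{br}$. Hence
$$|J_r(h-h_r,f)|^2\prec\eta N^{-1/2}\|\omega^r\|^2+\eta\int p(b-r)^2(h_b-h_r)^2\,db.\tag{25}$$
After integration over $r$, the last integral is a form in $h$. By (10) its multiplier is $\prec\min(1,Nk^2)/N\le C\bar B/(N\eta)$. So the noise, with $\bar B^{-1/2}$ on both sides, has rate $\prec N^{-1/2}/\eta$. The transposed bound follows in the same way.

The linear part of (24) propagates $\mathcal E$ from $t$ to $T$ by a factor $(\bar B_T/\bar B_t)^{1/2}\le1$ on each side. The quadratic part has norm at most $C\|\mathcal E\|^2/\eta$. Duhamel's formula and (17) give
$$\|\mathcal E\|\prec N^{-1/8},\qquad \|K-\bar K\|\prec N^{-1/8}/\eta,\tag{26}$$
the latter because $K-\bar K=[j]/\eta-(B-\bar B)/\eta^2$.

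Third, we turn this into entrywise information. Let $\Gamma,\Gamma'\in\{G,G^\dagger\}$, and let $|h|\prec p(\cdot-a)+\beta/N$ with $\beta\ge1$. Then $(|h|,\mathsf k)\prec\beta/(N\eta)$ and $\|\Pi[|h|]\Pi\|\prec\beta N^{-1/2}$. By Cauchy–Schwarz, the vector $\omega=\Gamma[h]\Gamma'_{\cdot b}$ obeys
$$\max|\omega|\prec\frac\beta{N\eta},\qquad \|\omega\|^2\prec\frac{\beta^2N^{-3/2}}{\eta^3}.\tag{27}$$
Varying $\Gamma$ in $(\Gamma[h]\Gamma')_{cb}$ therefore produces a drift $\prec\beta N^{-5/4}/\eta^2$. By the splitting in (18), the noise has rate
$$\prec N^{-3/4}\|\omega\|^2+N^{-1/4}\max|\omega|^2\prec\beta^2N^{-9/4}/\eta^3.$$
The same holds for $\Gamma'$. If $\beta=1$ or $\beta=\eta_t/\eta_T$, such single-factor variations integrate up to time $T$ to $\prec N^{-9/8}/\eta_T$.

Apply this to $v_x=G^\dagger_{cx}G_{xb}$, whose Itô term is $Kv$, and to
$$h_t=\big(1+(T-t)\bar K_T\big)\bar K_T(\cdot,a).$$
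This function solves $\dot h=-\bar K_th$, and by (13) it is admissible with $\beta=\eta_t/\eta_T$. The remaining drift of $(h,v)$ is $(h,(K-\bar K)v)$. Its part containing $j$ is $\prec\delta/(N\eta_t\eta_T)$.

For the other part we use $\bar B(v,v^*)\le C\eta\|v\|^2\prec1/N$. The multiplier $\bar B_t(1+(T-t)\bar K_T)^2$ is at most $C\eta_t^2/\eta_T$, so $\bar B(h,h)\prec\eta_t^2/(N\eta_T^2)$. By (26), this part is $\prec N^{-9/8}/(\eta_t\eta_T)$.

Consequently $(h_T,v_T)-(h_0,v_0)\prec N^{-9/8}/\eta_T$. For $b=c$ we have $(h_0,v_0)=(\bar K_T^2)_{ab}$. For $|b-c|\ge N^{2/3}$, $v_0$ is $O(e^{-cN^{4/3}})$. Together with the transposed argument this gives
$$(\bar KK-\bar K^2)_{ab},\quad (K\bar K-\bar K^2)_{ab},\quad (\bar Kv)_a\ \prec\ N^{-9/8}/\eta,\tag{28}$$
the last bound holding for $|b-c|\ge N^{2/3}$.

Fourth, we evaluate the entries of $K^2$, $R^2$ and $RR^\dagger$, which will be quadratic variations. Each is an integral of four resolvent entries. Single-factor variations are covered by (27) with $\beta=1$, taking for $h$ the product of two of the other factors.

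Each of the six Itô terms has the form $(v',Yv)$. Here $v$ and $v'$ are products of two entries and have norms $\prec(N\eta)^{-1/2}$. Up to conjugation and transposition, $Y$ is $G\circ G$, $G\circ G^\dagger$, $R$ or $K$.

By (20), the first two kernels and the part $D$ of $R$ contribute $\prec N^{-9/8}/\eta^2$. Whenever $Y=R$, the numbers $\|v\|^2$ and $\|v'\|^2$ are entries of $K^2$. So $\bar R$ contributes at most $CQ$, where $Q=\max_{a,b}(K^2)_{ab}$.

The kernel $K$ never occurs for $R^2$. For $K^2$ it gives $2(K^3)_{ab}$. Replacing the middle factor by $\bar K$ with (26), and using (28) twice, turns this into $2(\bar K^3)_{ab}$ with an error $\prec N^{-9/8}/\eta^2$. For $(RR^\dagger)_{ab}$ it gives two terms with $v_x=G^\dagger_{bx}G_{xa}$. These are $\prec N^{-9/8}/\eta^2$ when $|a-b|\ge N^{2/3}$, by (26) and (28).

Gronwall's inequality and (13) now give $Q\le C(\eta^{-1}+\ln N)/N$. Inserting this bound back, we find
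$$|(K^2-\bar K^2)_{ab}|,\ |(R^2)_{ab}|,\ |(RR^\dagger)_{ab}|\le\epsilon_t\equiv\frac{C(|\ln\eta|+\ln N)}N+\frac{N^{-9/8+C_0\kappa}}\eta,\tag{29}$$
the last for $|a-b|\ge N^{2/3}$. Note that $\int_0^1\epsilon_t\,dt\le C\ln N/N$.

Fifth, we remove the drift from (11). Put $\Lambda=N^{1/32}$ and $r_t=\Lambda(N/\eta)^{1/2}$. Multiply the first bound in (28) by $\eta/\nu$ and integrate over $|a-b|\le r_t/2$. By Chebyshev's inequality for $\eta\bar K/\nu$, the column $K_{\cdot b}$ has mass at least $(\nu/\eta)(1-N^{C_0\kappa}\Lambda^{-2})$ within distance $r_t$ of $b$. Its total mass is $(\nu+O(\delta))/\eta$. Hence
$$\int_{|x-b|>r_t}K_{xb}\,dx\prec\Lambda^{-2}/\eta,\tag{30}$$
and likewise for rows.

It follows that, for any function $v$, if $F$ is $Dv$ or a translate of it, then
$$(G[F]G)_{ab}\prec N^{-1/32}\max|v|/\eta^2.\tag{31}$$
To see this, normalize $\max|v|=1$, so that $|F|\le C/\eta$. The region $|x-a|>r_t$ contributes $\prec\Lambda^{-1}/\eta^2$ by (30). For the inner ball, write $v=v_1+v_2$, where $v_1$ is the restriction of $v$ to the correspondingly translated ball of twice the radius. There $Dv_2\prec\Lambda^{-1}/\eta$ by (14) and (30), which again contributes $\Lambda^{-1}/\eta^2$. Finally $\|Dv_1\|\prec N^{-1/8}r_t/\eta$, and pairing it with $\|G_{a\cdot}G_{\cdot b}\|\prec(N\eta)^{-1/2}$ gives $N^{-3/32}/\eta^2$.

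We now add a corrector, as in the perturbed test function method [15]. Let
$$f=\Psi g,\qquad \Psi=(T-t)\big(1+(T-t)\bar R_T\big).$$
Then $\dot\Psi=-1-2\bar R_t\Psi$, and by (14) $\Psi$ is a convolution of total variation $O(\eta)$. The function $f$ vanishes at $t=0$ and $t=T$. Since $dg=R(g\,dt-dW)$, Itô's formula gives
$$\begin{aligned}d(G+G[f]G)={}&-G[(1+\Psi\bar R)dW]G\\&-G[\Psi D\,dW]G-G[dW]G[f]G-G[f]G[dW]G\\&+\big\{G[Df+\Psi Dg]G+G[g]G[f]G+G[f]G[g]G\big\}dt\\&+G\big(G\circ\Psi R+G\circ(\Psi R)^T\big)G\,dt.\end{aligned}\tag{32}$$

The entries of the second line have rate $\prec N^{-5/4}/\eta$, by (18) and (20). Those of the third line are $\prec N^{-1/32}\delta/\eta$ by (31), the two cubic terms being only $O(\delta^2/\eta)$.

In the last line write $\Psi R=(T-t)R+\Psi'\bar R+\Psi'D$, where $\Psi'=(T-t)^2\bar R_T$. The rows of $\Psi'D$ have norm $\prec\eta N^{-5/8}$, and its columns have norm $\prec\eta^{3/2}N^{-1/2}$. Applying (22), (21) and (19) to the three parts bounds the entries of the last line by $\prec N^{-9/16}/\eta$. Integration yields
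$$G_T-m\Pi=-\int_0^TG[(1+\Psi\bar R)dW]G+\mathcal R,\qquad \mathcal R_{ab}\prec N^{-17/32}.\tag{33}$$

Each entry of the martingale in (33) has quadratic variation at most $C\int Q\,dt\le C\ln L/N$. By (17) it is at most $CN^{-1/2+3\kappa/2}$, which is much smaller than $\delta$. Together with (20) and (26), this improves all of (16). Outside the exceptional event, therefore, the flow reaches $t=1$ and all the estimates hold.

We can now read off the distributions. Call a random variable *small* if the probability that its modulus exceeds $y$ is at most $Ce^{-cNy^2/\ln N}+e^{-cN^{2\kappa}}$ for all $y>0$.

For the local density of states, take the imaginary part of the diagonal of (33) at $T=1$. Since $\|\Psi\bar R\|\le C\eta$, Eq. (29) shows that the quadratic variation is, up to $O(\ln N/N)$,
$$\frac12\int_0^1(K^2-\mathrm{Re}\,R^2)_{aa}\,dt\simeq\frac12\int_0^1(\bar K^2)_{aa}\,dt=\frac12\int_k\frac{|m|^4\hat p^2}{1-|m|^2\hat p}\simeq\frac{\ln L}{2N+1}.\tag{34}$$
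In the last step we used $1-|m|^2\asymp N/L^2$ and $1-\hat p\simeq(N+\frac12)k^2$. The modes with $Nk^2>1$ contribute $O(\|p\|^2)$. A continuous martingale is a Brownian motion evaluated at its quadratic variation. Hence $\rho/\nu=1+Z+\text{small}$, with $Z$ a centered Gaussian of variance $2\gamma u$.

For the box probability, let $\chi$ be the indicator of the box divided by its measure. At fixed $H$, the function $\psi$ is Gaussian with covariance $\mathrm{Im}\,G$. So $I_\chi=(\chi,|\psi|^2)$ is distributed as $\sum_i\mu_i|\zeta_i|^2$, where $\mu_i$ are the eigenvalues of $[\chi^{1/2}]\,\mathrm{Im}\,G\,[\chi^{1/2}]$. We claim that
$$\sum\mu_i=\nu+\text{small},\qquad \sum\mu_i^2=\frac u{2N+1}+O\Big(\frac{\ln N}N\Big),\qquad \max\mu_i\prec N^{-17/32}.\tag{35}$$

The first sum is $(\chi,\rho)$. Its martingale in (33) has rate at most $C(\chi,RR^\dagger\chi)$. Pairs of points closer than $N^{2/3}$ have weight $O(N^{-2/3})$ in this form and contribute $\prec N^{-5/3}/\eta$. By (29), the quadratic variation is thus $O(\ln N/N)$.

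The second sum is $\frac12(\chi,(K-\mathrm{Re}\,R)\chi)$. As $\chi\le2\pi/N^2$, we have $(\chi,\mathsf k)\prec1/N$. Hence $[\chi^{1/2}]G[\chi^{1/2}]$ has Hilbert–Schmidt norm $\prec N^{-1/2}$. With $G^\dagger G=\mathrm{Im}\,G/\eta$, it follows that (27) holds for $h=\chi$ with $\beta$ replaced by $\eta$. Single-factor variations of $(\chi,K\chi)$ and $(\chi,R\chi)$ therefore integrate to $\prec N^{-9/8}$, and the Itô terms are given by (29). The second sum thus equals $\frac12(\chi,\bar K_1\chi)+O(\ln N/N)$. Summing over $k$ as in (34), now with the cutoff $1/w$, gives the stated value.

For the last claim, multiply (33) on both sides by $[\chi^{1/2}]$. The term $m\Pi$ has norm $O(N^{-2})$, and the remainder has Hilbert–Schmidt norm $\prec N^{-17/32}$. Since $1+\Psi\bar R$ is bounded, the matrix martingale has rate at most
$$C\max_{\mathsf k}(\chi,\mathsf k)\,\big\|[\chi^{1/2}]GG^\dagger[\chi^{1/2}]\big\|\prec N^{-3/2}/\eta.$$
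Its norm is $\prec N^{-3/4}$, and (35) is proved.

Put $Z=(I_\chi-\sum\mu_i)/\nu$. For every nonexceptional $H$, averaging over $\zeta$ gives
$$\ln\langle e^{qZ}\rangle=-\sum_i\Big[\ln\Big(1-\frac{q\mu_i}\nu\Big)+\frac{q\mu_i}\nu\Big]=\gamma u\,q^2[1+o(1)],\tag{36}$$
uniformly for $|q|\le N^{1/2+\kappa}$. For the whole torus, (35) holds with $u=0$. The same formula and Chernoff's bound then show that its mean intensity is $\nu+\text{small}$. Hence $P/\lambda^2=1+Z+\text{small}$.

In both cases the intensity is now $1+Z+\text{small}$, with $Z$ centered and obeying (36). It differs from 1 by $\prec N^{-1/2}$.

Exceptional events do not affect its moments, because every fixed positive or negative moment is at most a power of $L$. Indeed, $\eta_*(\|H\|+3)^{-2}\le\mathrm{Im}\,G\le\eta_*^{-1}$ on the level, and $\|H\|$ has Gaussian tails on the scale $L$. In case (b) we also use that $\Pi[\chi]\Pi$ has trace 1 and norm $O(N^{-2})$, so that at least $cN^2$ of its eigenvalues exceed $1/2n$.

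Since $u\gg\ln N$, the small terms are negligible beside $Z$ in mean square. So $X-1$ has mean zero and variance $2\gamma u[1+o(1)]$. Taylor expansion to second order gives (5) and (6), and (36) with $q\asymp(\gamma u)^{-1/2}$ gives the normal limit.

Finally, (36) with $q\asymp\gamma^{-1/2}$ and the Gärtner–Ellis theorem give the tails (7) for $Z$. A small term exceeds a fixed fraction of $\sqrt\gamma\,u$ only with probability $e^{-cu^2/\ln N}+e^{-cN^{2\kappa}}$, which is below every power of $\lambda$. The tails of $\ln X$ are therefore the same, and the proof is complete.

At the band center, Eqs. (6) and (8) give $\alpha_0\simeq2+1/(4N+2)$ and the fractal dimension $D(2)\simeq2-1/(2N+1)$. The proof does not cover small $N$, but the formulas already describe the data of Ref. [3]. For $N=1,2$ they give $\alpha_0=2.167,\ 2.100$, against the reported $2.15\pm0.02,\ 2.09\pm0.01$. They give $D(2)=1.67,\ 1.80$, against $1.73\pm0.05,\ 1.82\pm0.05$.

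In conclusion, the log-normal intensities and the parabolic spectrum observed in higher Landau levels follow, for large $N$, from the microscopic Hamiltonian. The coefficient is the one anticipated by the $\sigma$ model, and it is now established together with the large deviations that define $f(\alpha)$. Since $\alpha_0-2$ remains of order $1/N$ up to $L=\exp(N^\kappa)$, Huckestein's crossover to a common value $\alpha_0>2$ cannot take place below that length.

The result concerns white noise and an energy window of about $N$ levels. It does not treat single eigenfunctions or potentials of finite range, and it leaves open the shape of the spectrum as $L\to\infty$ at fixed $N$.
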